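\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\fr}{\mathfrak}
\newcommand{\ab}{^{\mathrm{ab}}}
\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Nil}{Nil}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\BS}{BS}
\DeclareMathOperator{\HNN}{HNN}

\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}

\title{Quasi-Isometries of Solvable Groups of Finite Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

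\begin{document}

\begin{abstract}
A finitely generated solvable subgroup of $\GL_n(\Q)$ has a real model, a completely solvable Lie group on which it acts cocompactly but usually not properly. We show that the isomorphism type of the real model, modulo its hypercenter, is a quasi-isometry invariant. No finite presentation is assumed. For large classes of metabelian groups and of ascending HNN extensions of nilpotent groups, we deduce a complete quasi-isometric classification.
\end{abstract}

\maketitle

\section{Introduction}

In this paper a \emph{group of finite rank} is a finitely generated group that is virtually torsion-free solvable of finite Pr\"ufer rank. Equivalently, it is a finitely generated virtually solvable subgroup of some $\GL_n(\Q)$. Up to finite index, such a group is an extension
\[1\to U\to\Gamma\to\Z^d\to 1,\]
where the Fitting subgroup $U$ is torsion-free nilpotent, but need not be finitely generated. The \emph{real model} $G$ of $\Gamma$ is the Lie group obtained by replacing $U$ with its real Malcev completion $N$, replacing $\Z^d$ with $\R^d$, and replacing every eigenvalue of the conjugation action with its absolute value (Definition \ref{def:model}). For instance, if $A\in\mathrm{SL}_2(\Z)$ is hyperbolic, the real models of
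\[\Z^2\rtimes_A\Z,\qquad \BS(1,n),\qquad \Z[1/6]\rtimes_{3/2}\Z\]
are Sol in the first case and the affine group of the line in the other two.

These three groups act geometrically on horocyclic products. Caplinger and Levitin \cite{CL} proved that a finitely presented group with a geometric action on a horocyclic product of $\mathrm{CAT}(-\kappa)$ spaces (under mild nondegeneracy hypotheses) is virtually an ascending HNN extension of a virtually nilpotent group, and so has finite rank. Their work was motivated by the program of Farb--Mosher and Eskin--Fisher--Whyte, which asks how much of the algebra of a solvable group can be recovered from its coarse geometry. Our main result recovers the real model, up to one nilpotent normal subgroup, for every group of finite rank.

The \emph{hypercenter} $W$ of $G$ is the last term of its upper central series. It is trivial exactly when $G$ has trivial center. We call $\Gamma$ \emph{regular} if $N$ is the nilradical $\Nil(G)$, that is, if the logarithms of the absolute values of the eigenvalues span the dual of $\R^d$. Polycyclic groups and ascending HNN extensions of finitely generated nilpotent groups are regular. Objects attached to a second group $\Gamma'$ carry primes.

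\begin{Theorem}\label{thm:A}
Let $\Gamma$ and $\Gamma'$ be quasi-isometric groups of finite rank, with real models $G$ and $G'$. Then
\[G/W\cong G'/W'.\]
Moreover $G\cong G'$ if $G$ has trivial center, or if $\Gamma$ is regular and $W$ is abelian.
\end{Theorem}

Thus the geometry of $\Gamma$ determines the brackets and the Jordan blocks of $G/W$ along with its roots. Unless $\Gamma$ is virtually polycyclic, it is not quasi-isometric to $G$, and the first task is to locate $G$ inside its geometry. Fix a finitely generated subgroup $U_0\subset U$ that is a lattice in $N$. The \emph{height map} is the projection $\pi:G\to G/\Nil(G)$, and we use the same letter for the induced homomorphism on $\Gamma$.

\begin{Theorem}\label{thm:B}
Let $f:\Gamma\to\Gamma'$ be a quasi-isometry of groups of finite rank. Then $\dim G=\dim G'$, and there are a constant $R$ and a linear isomorphism $\ell:G/\Nil(G)\to G'/\Nil(G')$ such that, for all $x\in\Gamma$,
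\[d_{\mathrm{Haus}}\big(f(xU_0),f(x)U_0'\big)\le R\qquad\text{and}\qquad |\pi'(f(x))-\ell(\pi(x))|\le R.\]
\end{Theorem}

The subgroup $U_0$ is commensurated, so $\Gamma/U_0$ is the vertex set of a connected, locally finite $\Gamma$-graph. This graph carries the $p$-adic part of the geometry, and the classification problem separates into a real part and a $p$-adic part.

\begin{Theorem}\label{thm:C}
Let $\Gamma$ and $\Gamma'$ have finite rank, with $\Gamma$ regular and $W$ abelian. They are quasi-isometric if and only if there are an isomorphism $\theta:G\to G'$ taking $N$ to $N'$ and a quasi-isometry $\psi:\Gamma/U_0\to\Gamma'/U_0'$ such that $\pi'\psi-\ell\pi$ is bounded, where $\ell:\R^d\to\R^d$ is induced by $\theta$.
\end{Theorem}

The $p$-adic part is often built from trees. Let $T_k$ be the $(k+1)$-valent tree, with a height function $h$ for which each vertex has one neighbor above it and $k$ below.

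\begin{Def}[Tree type]\label{def:tree}
The group $\Gamma$ is of \emph{tree type} if there are a finite set $\Xi$ of epimorphisms $\Z^d\to\Z$ and integers $k_\xi\ge2$ such that $\Gamma/U_0$ is coarsely equivalent, compatibly with the projections to $\Z^d$, to
\[\Big\{(a,(v_\xi))\in\Z^d\times\prod_{\xi\in\Xi}T_{k_\xi}\ \Big|\ h(v_\xi)=\xi(a)\text{ for all }\xi\Big\}.\]
\end{Def}

Polycyclic groups are of tree type with $\Xi=\emptyset$. A properly ascending HNN extension of a finitely generated nilpotent group is of tree type by way of its Bass--Serre tree. So is every group with $U$ abelian (Lemma \ref{lem:abelian}).

\begin{Corollary}\label{cor:D}
Let $\Gamma$ and $\Gamma'$ be of tree type, with $\Gamma$ regular and $W$ abelian. They are quasi-isometric if and only if there are an isomorphism $G\to G'$ taking $N$ to $N'$, inducing $\ell$ on $\R^d$, and a bijection $\xi\mapsto\xi'$ from $\Xi$ to $\Xi'$ such that $k_\xi$ and $k'_{\xi'}$ are powers of a common integer and
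\[(\log k'_{\xi'})\;\xi'\circ\ell=(\log k_\xi)\;\xi .\]
\end{Corollary}

This classifies all regular groups of finite rank with abelian Fitting subgroup, finitely presented or not. As a second example, let $\Delta$ be a lattice in $N$ and let $\varphi\in\Aut(N)$ map $\Delta$ to a subgroup of index $k>1$. Suppose that $\varphi$ has no eigenvalue of modulus one, as is the case for the groups in \cite{CL}, and let $e^\delta$ be $\varphi$ with its elliptic part removed. Then $\HNN(\Delta,\varphi)$ and $\HNN(\Delta',\varphi')$ are quasi-isometric exactly when, for some positive integers $a,b$, we have $k^a=k'^{\,b}$ and some isomorphism $\fr n\to\fr n'$ carries $a\delta$ to $b\delta'$ plus an inner derivation.

\vspace{.3cm}

\noindent\textbf{Proof outline.} The group $\Gamma$ is covered by coarsely embedded copies of $G$, which we call leaves. It also has a commensurated polycyclic subgroup $P\supset U_0$. A degree argument shows that any coarsely embedded copy of a Lie group of the top dimension is coarsely a union of cosets of $P$. Leaves separate these cosets, so quasi-isometries permute them. The recent height theorem for unimodular Lie groups \cite{OAI}, applied inside each coset, leads to Theorem \ref{thm:B}.

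Restricting a quasi-isometry to one leaf gives a map $G\to G'$, and from it a cocycle over a measure-preserving action of $G$. We reduce the graph of this cocycle to a minimal connected subgroup $K\subset G\times G'$. The group $J=K\cap G'$ measures how far the cocycle is from a homomorphism. A scaling argument filters $J\cap N'$ by subgroups on whose successive quotients the cocycle is linear, and minimality of $K$ then forces $J$ to be abelian modulo $W'$. Integrating the cocycle over the cosets of this abelian group produces the isomorphism of Theorem \ref{thm:A}.

\subsection{Earlier classifications, and what remains}

Farb and Mosher classified the groups $\BS(1,n)$ \cite{FM1} and the finitely presented nonpolycyclic abelian-by-cyclic groups \cite{FM2}. Taback and Whyte \cite{TW} treated the groups $\Z[1/n]\rtimes\Z^k$, and Ahlin \cite{Ahl} found Jordan form invariants for nilpotent-by-cyclic groups. Coarse differentiation, introduced by Eskin--Fisher--Whyte \cite{EFW}, gave results for abelian-by-abelian Lie groups (Dymarz \cite{Dy}, Peng \cite{Pe}) and for Sol-like groups with Carnot or Carnot-by-Carnot factors (Ferragut \cite{Fe}, Dymarz--Fisher--Xie \cite{DFX}; see also Deng--Ni \cite{DN}). The preprint \cite{OAI} shows that virtual polycyclicity is a quasi-isometry invariant, without determining the Lie model.

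The use of coarse topology to preserve fibers goes back to \cite{FM1,FM2}, and was developed under finiteness hypotheses by Mosher--Sageev--Whyte \cite{MSW} and Margolis \cite{Ma}. The passage from quasi-isometries to cocycles is due to Shalom \cite{Sh}, and the subgroup $K$ is a bounded version of Zimmer's algebraic hull \cite{Zi}. Mean derivatives of cocycles between nilpotent groups appear in Austin \cite{Au} and Antonelli--Young \cite{AY}. Amenability is used to remove abelian shears in \cite{DFX}.

Theorem \ref{thm:A} stops short of a full classification in two ways. First, if $\Gamma$ is nilpotent then $W=G$, so removing the hypercenter from the statement would include the quasi-isometric classification of nilpotent groups, a case of Cornulier's conjecture \cite{Co}. We make no claim about that problem. Second, Theorem \ref{thm:C} leaves the following.

\begin{question}
What is the classification of the graphs $\Gamma/U_0$ up to height-respecting quasi-isometry when $\Gamma$ is not of tree type?
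\end{question}

\subsection{Overview of the paper}

Section \ref{sec:models} constructs real models and states the results that we quote. Section \ref{sec:B} proves Theorem \ref{thm:B}. Section \ref{sec:A} proves Theorem \ref{thm:A} from a statement about Lie groups, whose proof is independent of Section \ref{sec:B}. Section \ref{sec:C} proves Theorem \ref{thm:C} and Corollary \ref{cor:D}.

\section{Real models and their fibers}\label{sec:models}

Metrics on groups are left-invariant, and cosets are left cosets. We write $B_r$ for the ball of radius $r$ about the identity. Lie algebras are denoted by the corresponding gothic letters, and $\fr n\ab=\fr n/[\fr n,\fr n]$.

A simply connected solvable Lie group is \emph{completely solvable} if its adjoint representation is triangular over $\R$. The logarithms of the diagonal characters are its \emph{roots}, and their common kernel is the nilradical. The exponential map is a diffeomorphism. Connected subgroups are closed, intersections of connected subgroups are connected, and no proper connected subgroup is cocompact. The hypercenter is the largest connected normal subgroup on whose Lie algebra the group acts unipotently. These groups are uniformly contractible, and a coarsely Lipschitz map between two of them is at bounded distance from a Lipschitz map.

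\subsection{The real model}

Let $\Gamma$ have finite rank. By the structure theory of solvable minimax groups and the existence of nilpotent near-supplements \cite[Chapters 5 and 10]{LR}, we may pass to a subgroup of finite index and assume that
\begin{itemize}
\item $\Gamma$ is torsion-free, its Fitting subgroup $U$ is nilpotent, and $\Gamma/U=\Z^d$;
\item $\Gamma=UC$ for a finitely generated nilpotent subgroup $C$;
\item $\Ad(C)\subset\Aut(\fr n)$ lies in the identity component of its real Zariski closure.
\end{itemize}
We assume this from now on. Our results hold for any such choices.

The identity component just mentioned is nilpotent, so it is the direct product of a compact torus $T$ and a simply connected nilpotent group with positive eigenvalues. Write $\Ad(c)=\kappa(c)\alpha(c)$ accordingly. The homomorphism $\alpha$ extends to the Malcev completion $C_\R$. The completion $D$ of $U\cap C$ is a subgroup of both $N$ and $C_\R$. On $D$ the action $\alpha$ is by inner automorphisms of $N$. Also $T$ fixes $D\subset N$ pointwise, since $C$ acts unipotently on $\fr d$.

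\begin{Def}[Real model]\label{def:model}
The \emph{real model} of $\Gamma$ is $G=(N\rtimes_\alpha C_\R)/\{(z,z\inv)\mid z\in D\}$.
\end{Def}

This group is completely solvable, and $G/N=\R^d$. The torus $T$ acts on $G$ fixing $C_\R$, and $uc\mapsto(uc,\kappa(c))$ is a homomorphism $\Gamma\to G\rtimes T$. So $\Gamma$ acts isometrically on $G$ for a $T$-invariant Riemannian metric. Let $o:\Gamma\to G$ be the orbit map at the identity.

The eigenvalues of $\Gamma$ on the rational Lie algebra of $U$ are homomorphisms $\lambda_1,\dots,\lambda_m$ from $\Z^d$ to the multiplicative group of a number field. The nonzero roots of $G$ are the nonzero $\log|\lambda_i|$. The $\lambda_i$ are jointly injective, because an element acting unipotently on $\fr n$ generates with $U$ a nilpotent normal subgroup.

\subsection{Fibers and leaves}

Let $Q_0\subset\Z^d$ be the subgroup on which all $\lambda_i$ are algebraic units. It is the common kernel of the homomorphisms $v\circ\lambda_i$, where $v$ ranges over the finite places, so $\Z^d/Q_0\cong\Z^e$. Let $\tau$ denote both projections $\Gamma\to\Z^e$ and $G\to\R^e$, and let $\Gamma_0$ and $G_0$ be their kernels. Since its eigenvalues are units, every finitely generated subgroup of $\Gamma_0$ is polycyclic. Put
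\[P=\langle U_0,\,C\cap\Gamma_0\rangle .\]
We replace $U_0$ by its finite-index overgroup $P\cap U$, so that $U\cap C\subset U_0$.

A finitely generated group between $U_0$ and $U$ contains $U_0$ with finite index, as the Hirsch lengths agree. The same holds for $P$ and $\Gamma_0$. All these finitely generated groups act properly on $G$. It also follows that $U_0$ and $P$ are commensurated. In particular, their double cosets are finite unions of cosets, and cosets through nearby points are at bounded Hausdorff distance.

\begin{lemma}\label{lem:G0}
The group $P$ acts geometrically on $G_0$, which is unimodular and has nilradical $N$.
\end{lemma}

\begin{proof}
The first assertion holds because $U_0$ is a lattice in $N$ and $P/U_0=Q_0$. Elements of $Q_0$ have integral characteristic polynomials with constant term $\pm1$, which gives unimodularity. Only finitely many such polynomials have their zeros in a given disc. So $(\log|\lambda_i|)_i$ is a proper map on $Q_0$, and its linear extension to $G_0/N$ is injective.
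\end{proof}

Set $\Lambda=CU_0\subset\Gamma$. We call the left translates of $\Lambda$ \emph{leaves}.

\begin{lemma}\label{lem:leaf}
The map $o:\Lambda\to G$ is a coarse equivalence. For $\gamma\in\Gamma$, the maps $o:\gamma U_0\to o(\gamma)N$ are coarse equivalences with uniform control.
\end{lemma}

\begin{proof}
The second assertion follows by equivariance from the case $\gamma=1$. It implies that $o(\Lambda)$ is coarsely dense. The map $o$ is Lipschitz. If $o(cu)$ and $o(c'u')$ are within distance $r$, then $c\inv c'\in S(U\cap C)$ for a finite set $S\subset C$ depending only on $r$. So $(cu)\inv c'u'$ lies in $U_0SU_0$. This is a finite union of cosets of $U_0$, so $o$ is proper on it, and $(cu)\inv c'u'$ is bounded.
\end{proof}

We write $\iota:G\to\Lambda$ for a coarse inverse of $o$.

\subsection{Three quoted theorems}

\begin{thm}[Uniform bounded height, \cite{OAI}]\label{thm:OAI}
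Let $G$ be a unimodular completely solvable group, with height map $\pi$. There is a finite subgroup $\mathcal A\subset\GL(G/\Nil(G))$ with the following property. For every self-quasi-isometry $q$ of $G$ there is $A_q\in\mathcal A$ such that $|\pi q(g)-\pi q(1)-A_q\pi(g)|$ is bounded, in terms of $G$ and the quasi-isometry constants alone.
\end{thm}

\begin{thm}[Pansu \cite{Pa1,Pa2}]\label{thm:Pansu}
The asymptotic cone of a simply connected nilpotent Lie group $N$ is its associated Carnot group, whose first layer is $\fr n\ab$. A bilipschitz homeomorphism of Carnot groups is almost everywhere differentiable, and its differentials are graded isomorphisms with the same bilipschitz constant.
\end{thm}

\begin{thm}[Guichardet \cite{Gu}; see also \cite{Sh}]\label{thm:Gui}
A continuous $1$-cocycle of a connected nilpotent Lie group, in a unitary representation without nonzero invariant vectors, is a locally uniform limit of coboundaries. In particular it has sublinear growth.
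\end{thm}

We need the first of these for maps between two different groups.

\begin{lemma}\label{lem:twogroups}
Let $\phi:G\to G'$ be a quasi-isometry of unimodular completely solvable groups with $\phi(1)=1$. Then $d_{\mathrm{Haus}}(\phi(\Nil G),\Nil G')$ is bounded in terms of $G$, $G'$ and the quasi-isometry constants.
\end{lemma}

\begin{proof}
Conjugating the left translations of $G$ by $\phi$ gives self-quasi-isometries $q_g$ of $G'$ with uniform constants. The map $g\mapsto A_{q_g}$ is a homomorphism from a divisible group to a finite group, so it is trivial. Hence $\pi'\phi$ is a quasimorphism. As $G$ is solvable, $\pi'\phi$ is at bounded distance from a homomorphism $\lambda$. This homomorphism is locally bounded and has coarsely dense image, so it is continuous and onto.

Now $\phi$ induces a coarse equivalence between the connected group $\ker\lambda$ and $\Nil G'$. So $\ker\lambda$ has polynomial growth, and being completely solvable it is nilpotent \cite{Gv}. Thus $\ker\lambda\subset\Nil G$, and $\dim G/\Nil G\le\dim G'/\Nil G'$. By symmetry equality holds, and $\ker\lambda=\Nil G$. This proves finiteness for one $\phi$. Any other quasi-isometry differs from this one by a self-quasi-isometry, so Theorem \ref{thm:OAI} gives the uniform bound.
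\end{proof}

\section{Proof of Theorem \ref{thm:B}: quasi-isometries preserve fibers and heights}\label{sec:B}

There are three steps. We show that top-dimensional submanifolds of $\Gamma$ are coarsely unions of cosets of $P$, then that quasi-isometries permute the cosets of $P$ and of $U_0$, and finally that they act linearly on heights.

\subsection{Step 1: Top-dimensional submanifolds are unions of fibers}

The Rips complexes of $\Gamma$ need not be highly connected, so we build a complex of the right dimension adapted to the given map.

\begin{lemma}\label{lem:saturate}
Let $F$ be a completely solvable group and $f:F\to\Gamma$ a coarse embedding. Then $\dim F\le\dim G$. If equality holds, then $f(x)P$ lies in the $R$-neighborhood of $f(F)$ for every $x\in F$, where $R$ depends only on $F$, $\Gamma$ and the control functions of $f$.
\end{lemma}

\begin{proof}
All bounds below depend only on the stated data. Put $n=\dim G$, and choose a continuous $g:F\to G$ at bounded distance from $o\circ f$. Triangulate $\R^e$ periodically with vertex set $\Z^e$, and let $t_v(x)$ be the barycentric coordinates of $\tau g(x)$.

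Choose $r$ so that $f(x)B_r$ meets $\tau\inv(v)$ whenever $t_v(x)>0$, and so that $d(f(x),f(x'))\le r$ whenever $d(x,x')\le1$. Let $P_*=\langle P,\Gamma_0\cap B_{3r}\rangle$. If $t_v(x)>0$, then $f(x)B_r\cap\tau\inv(v)$ lies in a single coset $y_v(x)\in\Gamma/P_*$, and $y_v$ is locally constant on $\{t_v>0\}$.

Let $Y$ be the simplicial complex on $\Gamma/P_*$ whose simplices are the sets of cosets that meet a common $r$-ball and are mapped by $\tau$ bijectively onto the vertices of a simplex. It is locally finite, since $P_*$ is commensurated, and $\dim Y\le e$. Define
\[X=\{(y,z)\in Y\times G\mid \tau(y)=\tau(z)\}\cong Y\times\R^{n-e},\qquad \Psi(x)=\Big(\sum_v t_v(x)y_v(x),\ g(x)\Big).\]
Then $\Psi:F\to X$ is continuous. Since $P_*$ acts properly on $G$, we have:
\begin{itemize}
\item[$(*)$] two points of $\Gamma$ that are close to the same coset of $P_*$, and have close images under $o$, are close in $\Gamma$.
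\end{itemize}
Cover $X$ by the products of open vertex stars in $Y$ with unit balls in $G$. By $(*)$, their preimages under $\Psi$ have uniformly bounded diameter. In particular $\Psi$ is proper, and $Z=\Psi(F)$ is closed and of dimension at most $n$.

Refine the induced cover of $Z$ to one with nerve of dimension at most $n$. Send each vertex of the nerve to a point in the preimage of the corresponding set, and extend over the nerve using the uniform contractibility of $F$. This gives a continuous map $\Phi:Z\to F$ with $\Phi\Psi$ at bounded distance from the identity. So $\Phi$ is proper and $\Phi\Psi$ is properly homotopic to the identity.

Fix $x\in F$ and a small open ball $B$ about it, and put $O=\Phi\inv(B)$ and $m=\dim F$. In \v Cech cohomology with compact supports and coefficients $\Z/2$, the composite
\[H^m_c(B)\xrightarrow{\Phi^*}H^m_c(O)\longrightarrow H^m_c(Z)\xrightarrow{\Psi^*}H^m_c(F)\]
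is an isomorphism of nonzero groups. So the middle map is nonzero, and $m\le n$.

Suppose $m=n$. For an open $e$-simplex $\sigma$ of $Y$, the part $X_\sigma$ of $X$ above it is open in $X$ and is a connected $n$-manifold. The complement of the $X_\sigma$ has dimension less than $n$, so $\bigoplus_\sigma H^n_c(O\cap X_\sigma)\to H^n_c(O)$ is onto. Hence there is a $\sigma$ with $O\cap X_\sigma\neq\emptyset$ and $H^n_c(Z\cap X_\sigma)\ne0$. A closed proper subset of a connected $n$-manifold has $H^n_c=0$. Therefore $X_\sigma\subset Z$.

Pick $x'$ with $\Psi(x')=(y,z)\in O\cap X_\sigma$. Then $x'$ is close to $x$. Let $\gamma P_*$ be a vertex of $\sigma$, with $\gamma\in f(x')B_r$. For $p\in P$, the point $(y,\gamma p\gamma\inv\cdot z)$ lies in $X_\sigma$, so it equals $\Psi(x'')$ for some $x''$. Now $f(x'')$ is close to $\gamma P_*$, and $o(f(x''))$ is close to $o(\gamma p)$. By $(*)$, $f(x'')$ is close to $\gamma p$. So $\gamma P$, and with it $f(x)P$, lies in a bounded neighborhood of $f(F)$.
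\end{proof}

\subsection{Step 2: Fibers are preserved}

Let $f:\Gamma\to\Gamma'$ be a quasi-isometry. Applying Lemma \ref{lem:saturate} to $f\iota$, and likewise to a coarse inverse of $f$, gives $\dim G=\dim G'$. We may therefore apply its second assertion, with one constant $R$, to the restrictions of $f$ to all leaves.

Suppose that $f(x)$ and $f(y)$ are within a fixed distance of the same coset of $P'$. Then $y$ is within a uniform distance $r$ of every leaf through $x$. For $u\in U_0$, the leaf $xu\inv\Lambda$ passes through $x$. So $w=x\inv y$ satisfies
\[uw\in CU_0B_r\qquad\text{for all }u\in U_0 .\]
Write $w=c_1u_1b_1$ and $uw=c_2u_2b_2$ accordingly. The image of $c_1\inv c_2$ in $\Z^d$ is bounded, so $c_1\inv c_2\in SU_0$ for a fixed finite set $S$. Thus
\[w\inv uw\in U\cap B_rU_0SU_0B_r .\]
The right side lies in finitely many cosets of $U_0$, and so in a finitely generated subgroup of $U$ that does not depend on $w$ or $u$. Hence the matrix of $\Ad(w\inv)$, in a fixed rational basis, has bounded denominators. It follows that $|\lambda_i(w)\inv|_v$ is bounded for each finite place $v$. Exchanging $x$ and $y$ bounds $|\lambda_i(w)|_v$ as well.

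So $\tau(w)$ is bounded. Then $c_1$ lies in a fixed finite union of cosets of $C\cap\Gamma_0$, and $w$ is at bounded distance from $P$. We have shown that a coarse inverse of $f$ carries each coset of $P'$ uniformly close to a coset of $P$. By symmetry, $f$ restricts to coarse equivalences $xP\to f(x)P'$, up to bounded error and with uniform control.

By Lemma \ref{lem:G0}, these restrictions give quasi-isometries $G_0\to G_0'$ with uniform constants, between unimodular groups with nilradicals $N$ and $N'$. Lemma \ref{lem:twogroups} now bounds $d_{\mathrm{Haus}}(f(xU_0),f(x)U_0')$ independently of $x$.

\subsection{Step 3: Heights are preserved}

Normalize $f(1)=1$. By Step 2, there are quasi-isometries $\phi_x:N\to N'$, with constants independent of $x$, such that $\phi_x(U_0)\subset U_0'$ and $f(xu)$ is uniformly close to $f(x)\phi_x(u)$ for $u\in U_0$. For $u$ in a finite-index subgroup of $U_0$ we have $xux\inv\in U_0$, and this element is at distance $|x|$ from $xu$. Hence, for each $x$, the map $\phi_x$ is at finite distance from $\Ad(f(x))\inv\circ\phi_1\circ\Ad(x)$, where $\Ad$ denotes conjugation on $N$ and $N'$.

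Pass to asymptotic cones, and let $\rho:\fr n\ab\to(\fr n')\ab$ be the first layer of a differential of the map induced by $\phi_1$. By Theorem \ref{thm:Pansu}, the linear maps
\[\rho_x=\Ad(f(x))\inv\,\rho\,\Ad(x),\qquad x\in\Gamma,\]
and their inverses are uniformly bounded.

The groups act on the abelianizations through $\Z^d$ and $\Z^{d'}$. Complexify, and choose bases adapted to the generalized eigenspaces. Let $\chi_i$ and $\chi'_j$ be the logarithms of the absolute values of the corresponding eigenvalues. Since $\det\rho\neq0$, we may number the bases so that all diagonal entries of $\rho$ are nonzero.

Each block of $\rho_x$ is obtained from that of $\rho$ by a scalar and an element of a unipotent group. A unipotent group keeps a nonzero vector away from $0$, since it fixes its leading coordinate in a triangular basis. Hence every difference $\chi_i(x)-\chi_i'(f(x))$ is bounded above. Their sum is $\log|\det\rho_x|-\log|\det\rho|$, which is bounded, so each of them is bounded.

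Since $f$ is coarsely onto, the $\chi_i$ and the $\chi_i'$ satisfy the same linear relations. They span the duals of $G/\Nil G$ and $G'/\Nil G'$, because every nonzero root is a sum of them. The isomorphism $\ell$ defined by $\chi_i'\circ\ell=\chi_i$ completes the proof of Theorem \ref{thm:B}. \qed

\section{Proof of Theorem \ref{thm:A}: averaging to a homomorphism}\label{sec:A}

Theorem \ref{thm:A} follows from a statement about Lie groups. The map in it need not be a quasi-isometry, and the groups need not be unimodular.

\begin{prop}\label{prop:core}
Let $G,G'$ be completely solvable, and let $N\supset[G,G]$ and $N'\supset[G',G']$ be connected nilpotent subgroups. Let $\phi:G\to G'$ be a coarsely Lipschitz map such that
\begin{enumerate}
\item[(a)] $\pi'\phi-\ell\pi$ is bounded for some linear isomorphism $\ell$;
\item[(b)] up to bounded error, $\phi$ restricts to coarse equivalences $gN\to\phi(g)N'$, uniformly in $g$.
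\end{enumerate}
Then there is a continuous homomorphism $G\to G'/W'$ whose kernel lies in $W$. If $N$ and $N'$ are the nilradicals and $W$ is abelian, then there is an isomorphism $\theta:G\to G'$ with $\pi'\theta=\ell\pi$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Theorem \ref{thm:B} and Lemma \ref{lem:leaf}, the map $\phi=o'\circ f\circ\iota$ satisfies (a) and (b). So $\dim G/W\le\dim G'/W'$, and equality holds by symmetry. The homomorphism is therefore onto, with kernel $W$. If $W$ is trivial, then $\dim G=\dim G'$ forces $W'$ to be trivial too.

Finally, $N$ and $N'$ are quasi-isometric and so have the same dimension. The nilradicals also have the same dimension, by Theorem \ref{thm:B}. Hence $\Gamma'$ is regular when $\Gamma$ is, and the last assertion of the proposition applies.
\end{proof}

The rest of this section proves Proposition \ref{prop:core}.

\subsection{Step 1: The cocycle and its hull}

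We may assume that $\phi$ is Lipschitz. Let $X$ be the closure of the set of maps $\phi(g)\inv\phi(g\,\cdot)$ in the compact-open topology. It is compact, and $G$ acts on the right by $(xg)(p)=x(g)\inv x(gp)$. Since $G$ is amenable, $X$ carries an ergodic invariant probability measure. The map $c(g,x)=x(g)$ satisfies
\[c(gg',x)=c(g,x)\,c(g',xg).\]
A \emph{change of gauge} replaces $c$ by $b(x)\inv c(g,x)b(xg)$, where $b:X\to G'$ is bounded and Borel. In every gauge, the maps $c(\cdot,x)$ are coarsely Lipschitz and satisfy (a) and (b) uniformly in $x$, and $g\mapsto c(g,\cdot)$ is continuous in measure. Identities involving $c$ are meant for each group element and almost every $x$.

We use two elementary facts. First, for $g,p\in G$ and $p'=gpg\inv$,
\begin{equation}\label{eq:conj}
c(p',x)=\big(c(g,x)\,c(p,xg)\,c(g,x)\inv\big)\,\epsilon,\qquad \epsilon=c(g,x)\,c(g,xp')\inv,
\end{equation}
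and for fixed $g$ the error $\epsilon$ is bounded independently of $p$ and $x$. Second, a bounded real cocycle $w$ of a subgroup has the form $w(p,x)=\beta(x)-\beta(xp)$, where $\beta$ is the supremum of the functions $w(p,\cdot)$ in the lattice $L^\infty(X)$. So bounded cocycles with values in a vector group can be removed by a change of gauge.

In particular, by (a) we can arrange that $\pi'c(g,x)=\ell\pi(g)$. Among all gauges and all connected subgroups
\[K\subset\{(g,g')\in G\times G'\mid\pi'(g')=\ell\pi(g)\}\]
containing the values of $k(g,x)=(g,c(g,x))$, choose a pair with $\dim K$ minimal. Let $H$ be the projection of $K$ to $G'$, and let $J=K\cap G'$. Then $K/J=G$, the group $J$ is connected, normal in $H$ and contained in $\Nil G'$, and $H\cdot\Nil G'=G'$. The coset $c(g,x)J$ does not depend on $x$. From now on we change gauge only by $J$-valued maps, which does not affect $K$.

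\begin{lemma}\label{lem:inv}
Let $V$ be a finite-dimensional $K$-module that is triangular over $\R$ and on which $J$ acts unipotently. If $s\in L^\infty(X,V)$ satisfies $s(x)=k(g,x)s(xg)$, then $s$ is constant and its value is fixed by $K$.
\end{lemma}

\begin{proof}
Let $\R e\subset V$ be an invariant line. By induction on $\dim V$, the map $s$ takes values in a $K$-invariant affine line $v+\R e$. The group $J$ acts on this line by translations. If it acts nontrivially, then $s(x)=b(x)v$ for a bounded Borel map $b:X\to J$. After the change of gauge $b$, the cocycle $k$ takes values in the stabilizer of $v$. This is a connected subgroup of codimension one in $K$, contradicting minimality.

So the action on the affine line factors through $G$, and the point $\int s$ is fixed. Write $s-\int s=\sigma e$. Then $\sigma(x)=\chi(g)\sigma(xg)$ for a positive character $\chi$ of $G$. If $\sigma\neq0$, comparing norms gives $\chi=1$. But then $\sigma$ is constant by ergodicity, and it has mean zero. Hence $\sigma=0$.
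\end{proof}

The lemma applies to the space of linear maps from a $K$-subquotient of $\fr g$ to a $K$-subquotient of $\fr g'$. Since $J$ acts trivially on $\fr g$, \emph{the image of any $K$-equivariant map of this kind is fixed pointwise by $J$}.

\subsection{Step 2: Mean derivatives}

\begin{Def}
Let $L\subset N$ and $M\subset N'$ be connected normal subgroups of $G$ and $H$ respectively. The pair $(L,M)$ is \emph{matched} if $c(p,x)\in M$ for $p\in L$, and $c(L,x)$ is at uniformly bounded Hausdorff distance from $M$ for almost every $x$.
\end{Def}

For a matched pair, the maps $c(\cdot,x)$ give coarse equivalences $L\to M$ with uniform control. These are quasi-isometries, with uniform constants, for the intrinsic metrics.

We record how to obtain new matched pairs. Suppose that $(L,M)$ is matched, that $M^\flat\subset M$ is connected and normal in $H$, and that on $L$ the cocycle agrees modulo $M^\flat$ with a continuous $K$-equivariant homomorphism $\vartheta:L\to M/M^\flat$. The image of $\vartheta$ is coarsely dense, so $\vartheta$ is onto. If $c(p,x)$ is close to $M^\flat$, then $\vartheta(p)$ is bounded, so $p$ is close to $\ker\vartheta$. Hence $(\ker\vartheta,M^\flat)$ is matched. Null sets cause no trouble here, as it is enough to take $p$ in countable dense subsets of $L$ and $\ker\vartheta$.

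To find a first pair, note that $c$ is bounded on $N$ modulo $N'$. Modulo $N'J$ it is a homomorphism to a vector group, hence trivial on $N$. So a $J$-valued change of gauge arranges that $c(p,x)\in N'$ for $p\in N$. By (b), the connected group $H\cap N'$ is cocompact in $N'$. Thus $N'\subset H$, the group $H$ is normal in $G'$, and $(L_0,M_0)=(N,N')$ is matched. Modulo $M_1=J\cap N'$, the cocycle is a $K$-equivariant homomorphism on $N$. Let $L_1$ be its kernel. Then $(L_1,M_1)$ is matched.

Let $(L,M)$ be any matched pair. For $p\in L$, let $\bar c(p,x)$ be the image of $c(p,x)$ in $\fr m\ab$. Let $\mathcal I$ be the $\sigma$-algebra of $L$-invariant sets, which is preserved by $G$.

\begin{lemma}\label{lem:mean}
There is a $K$-equivariant linear isomorphism $\rho:\fr l\ab\to\fr m\ab$ such that $\E[\bar c(p,\cdot)\mid\mathcal I]=\rho(p)$ for all $p\in L$. The cocycle $u=\bar c-\rho$ satisfies $\|u(p,\cdot)\|_2=o(|p|_L)$.
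\end{lemma}

\begin{proof}
The conditional expectation is additive and locally bounded in $p$. So it is given by a bounded measurable family of linear maps $\rho_x$. The last assertion, with $\rho_x$ in place of $\rho$, is Theorem \ref{thm:Gui}. In \eqref{eq:conj} with $p\in L$, the error $\epsilon$ lies in $M$, so the action of $c(g,x)$ on $\fr m\ab$ is an $L$-invariant function of $x$. Taking conditional expectations shows that $\rho_x\Ad(g)-\Ad(c(g,x))\rho_{xg}$ is a bounded function on $\fr l\ab$. Being linear, it vanishes. By Lemma \ref{lem:inv}, $\rho_x=\rho$ is constant and $K$-equivariant.

Suppose that a nonzero functional $y$ on $\fr m\ab$ kills the image of $\rho$. Fix $\eta>0$. The $R$-ball of $L$ has an $\eta R$-net whose cardinality is bounded independently of $R$. For large $R$, sublinearity gives a set of $x$ of positive measure for which $|y\bar c(p,x)|\le\eta R$ on this net. The corresponding quasi-isometries send the $R$-ball of $L$ into $\{|y|\le C\eta R\}$, with $C$ independent of $\eta$. But the image is coarsely dense in the $(R/C)$-ball of $M$. This is absurd for small $\eta$. So $\rho$ is onto, and $\dim\fr l\ab=\dim\fr m\ab$ by Theorem \ref{thm:Pansu}.
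\end{proof}

In particular $J$ acts trivially on $\fr m\ab$, which is therefore a $G$-module isomorphic to $\fr l\ab$. Equation \eqref{eq:conj} becomes
\begin{equation}\label{eq:u}
u(gpg\inv,x)=g\cdot u(p,xg)+O_g(1).
\end{equation}

\subsection{Step 3: The fastest direction is rigid}

\begin{lemma}\label{lem:rigid}
Let $(L,M)$ be matched, and suppose that $G$ does not act unipotently on $\fr l\ab$. Then $y\circ u$ is bounded for some nonzero functional $y$ on $\fr m\ab$.
\end{lemma}

\begin{proof}
Choose $a\in G$ whose largest eigenvalue $\lambda$ on $\fr l\ab\cong\fr m\ab$ exceeds $1$. Choose $y\neq0$ with $y\circ a=\lambda y$, and put $w=y\circ u$. The operator
\[(\mathcal Tw)(p,x)=\lambda\inv w(apa\inv,xa\inv)\]
preserves cocycles and contracts the supremum norm by $\lambda\inv$. By \eqref{eq:u}, $\mathcal Tw-w$ is bounded. So $\mathcal T^nw$ converges uniformly to a $\mathcal T$-invariant cocycle $w_\infty$ at bounded distance from $w$. The function $\delta(p)=\|w_\infty(p,\cdot)\|_2$ is symmetric and subadditive, and
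\[\delta(apa\inv)=\lambda\,\delta(p),\qquad \delta(p)=o(|p|_L).\]
It suffices to prove that $\delta=0$.

Let $Z$ be the largest connected normal subgroup of $L$ on which $\delta$ vanishes. It is normalized by $a$, and $\delta$ descends to $L/Z$. Suppose that $L/Z$ is nontrivial. Its abelianization is a nonzero quotient of $\fr l\ab$, so $a$ has an eigenvector $v\in\fr l/\fr z$ with eigenvalue $0<\mu\le\lambda$. For every $t$, sublinearity gives
\[\delta(\exp tv)=\lambda^{-n}\delta(\exp t\mu^nv)\longrightarrow0 .\]

Let $k\ge0$ be maximal such that some bracket $z=[x_1,[x_2,\dots,[x_k,v]]]$ in $\fr l/\fr z$ is nonzero. These brackets span a nonzero, central, $a$-invariant subspace $\fr s$. By maximality of $k$, the element $\exp tz$ is the iterated group commutator of $\exp x_1,\dots,\exp x_k$ with $\exp tv$. Subadditivity therefore bounds $\delta(\exp tz)$ independently of $t$, and so $\delta$ is bounded on $\exp\fr s$. Conjugation by $a$ preserves $\exp\fr s$ and multiplies $\delta$ by $\lambda$, so $\delta$ vanishes there. This contradicts the choice of $Z$.
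\end{proof}

We now construct a descending chain of matched pairs, starting from $(L_1,M_1)$. Given $(L_j,M_j)$, stop if $G$ acts unipotently on $\fr l_j\ab$. Otherwise, the functionals $y$ with $y\circ u$ bounded form a nonzero subspace, which is $G$-invariant by \eqref{eq:u}. Let $M_{j+1}\subsetneq M_j$ be their common kernel. After an $M_j$-valued change of gauge, $c$ agrees on $L_j$ with $\rho$ modulo $M_{j+1}$. This change does not disturb the earlier stages. Let $L_{j+1}$ be the kernel of the resulting homomorphism. Then $(L_{j+1},M_{j+1})$ is matched.

The process ends with chains
\[N=L_0\supset L_1\supset\dots\supset L_r,\qquad N'=M_0\supset M_1\supset\dots\supset M_r\]
and $K$-equivariant isomorphisms $\vartheta_j:L_j/L_{j+1}\to M_j/M_{j+1}$, for $0\le j<r$, such that
\begin{equation}\label{eq:linear}
c(p,x)M_{j+1}=\vartheta_j(p)\qquad(p\in L_j).
\end{equation}
The group $K$ acts unipotently on $\fr l_r\ab\cong\fr m_r\ab$, and hence on $\fr l_r$ and $\fr m_r$.

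\subsection{Step 4: The group $J$ is abelian modulo the hypercenter}

\begin{lemma}\label{lem:central}
We have $[J,M_1]\subset[M_r,M_r]$ and $[J,J]\subset W'$.
\end{lemma}

\begin{proof}
Work in $H/[M_r,M_r]$. We show by downward induction that $M_j$ is central in $J$, for $j=r,\dots,1$. The case $j=r$ follows from Lemma \ref{lem:mean}.

Assume that $M_{j+1}$ is central in $J$, and let $\mathcal I$ be the $\sigma$-algebra of $L_j$-invariant sets. For $v\in\fr l_j$, put
\[D_x(v)=\E[\log c(\exp v,\cdot)\mid\mathcal I](x)\in\fr m_j.\]
By \eqref{eq:linear}, $\log c(p,\cdot)$ is constant modulo the central subalgebra $\fr m_{j+1}$. So when the cocycle identity on $L_j$ is expanded by the Baker--Campbell--Hausdorff formula, all the bracket terms are constant. It follows that $\exp\circ D\circ\log$ is a homomorphism from $L_j$ to the nilpotent group $L^\infty(X,M_j)$. By the Malcev correspondence $D$ is $\Q$-linear in $v$. It is locally bounded, so it is linear.

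Take $p\in L_j$ in \eqref{eq:conj}. By \eqref{eq:linear} and the equivariance of $\vartheta_j$, the error $\epsilon$ lies in $M_{j+1}$, and so it centralizes $M_j$. Hence $\Ad(c(g,x))|_{\fr m_j}$ is $\mathcal I$-measurable. Taking logarithms and conditional expectations in \eqref{eq:conj} shows that the linear map $D_x\Ad(g)-\Ad(c(g,x))D_{xg}$ is a bounded function on $\fr l_j$. So it is zero. By Lemma \ref{lem:inv}, $D$ is constant and its image is fixed by $J$. Since $D(\fr l_j)+\fr m_{j+1}=\fr m_j$, the induction is complete.

For the second assertion, note that $[\fr h,\fr j]\subset\fr j\cap\fr n'=\fr m_1$. The Jacobi identity gives $[\fr h,[\fr j,\fr j]]\subset[\fr m_1,\fr j]\subset\fr m_r$. So $H$ acts unipotently on the ideal $\fr m_r+[\fr j,\fr j]$, which therefore lies in the hypercenter of $H$. That hypercenter is normal in $G'$, since $H$ is. The roots of $G'$ occurring in it vanish on $H\cdot\Nil G'=G'$. So it is contained in $W'$.
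\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:core}]
The image $\bar J$ of $J$ in $G'/W'$ is a vector group normalized by $H$. For each $g$, the image of $c(g,\cdot)$ is a bounded function with values in a single coset of $\bar J$, and this coset is an affine space. Define
\[\theta(g)=\int_Xc(g,x)\,dx\ \in\ G'/W'.\]
Multiplication is affine on the product of two such cosets, and the measure is invariant. So $\theta$ is a continuous homomorphism. Its kernel $S$ is connected.

Let $0\le j<r$. By \eqref{eq:linear}, for $p\in L_j$ the element $\theta(p)$ lies in the image of the coset $\vartheta_j(p)$. So $\vartheta_j$ embeds $(\fr s\cap\fr l_j)/(\fr s\cap\fr l_{j+1})$ equivariantly in
\[\big(\fr m_j\cap(\fr m_{j+1}+\fr w')\big)/\fr m_{j+1}\cong(\fr m_j\cap\fr w')/(\fr m_{j+1}\cap\fr w'),\]
on which $K$ acts unipotently. The group $G$ also acts unipotently on $\fr s\cap\fr l_r$ and on $\fr s/(\fr s\cap\fr n)$. Hence it acts unipotently on $\fr s$, and $S\subset W$.

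Now suppose that $N$ and $N'$ are the nilradicals and that $W$ is abelian. Then $J=M_1$. The group $L_r\subset W$ is abelian, so the quasi-isometric group $M_r$ is abelian by Theorem \ref{thm:Pansu}. By Lemma \ref{lem:central}, $J$ itself is abelian, and the same integral defines a homomorphism $\theta:G\to G'$. It induces $\ell$ on $G/N$, the map $\vartheta_j$ on $L_j/L_{j+1}$, and the map $\rho$ of Lemma \ref{lem:mean} on $L_r$. All of these are isomorphisms, so $\theta$ is one.
\end{proof}

\section{Proofs of Theorem \ref{thm:C} and Corollary \ref{cor:D}: classification}\label{sec:C}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $f:\Gamma\to\Gamma'$ be a quasi-isometry. By Theorem \ref{thm:B} it induces a quasi-isometry $\psi:\Gamma/U_0\to\Gamma'/U_0'$ with $\pi'\psi-\ell\pi$ bounded. As in the proof of Theorem \ref{thm:A}, the group $\Gamma'$ is regular, and Proposition \ref{prop:core} gives an isomorphism $\theta$ inducing the same $\ell$.

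Conversely, suppose $\theta$ and $\psi$ are given. The group $\Gamma$ acts properly on $G\times\Gamma/U_0$, and cocompactly on the subspace $\{(g,y)\mid\pi(g)=\pi(y)\}$. So it is coarsely equivalent to that subspace, and likewise for $\Gamma'$. The quasi-isometry $\theta\times\psi$ carries the first subspace to within finite Hausdorff distance of the second. Hence $\Gamma$ and $\Gamma'$ are coarsely equivalent, and so quasi-isometric.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:D}]
Let $Y$ and $Y'$ be the spaces of Definition \ref{def:tree}. By Theorem \ref{thm:C}, we must decide when there is a coarse equivalence $\psi:Y\to Y'$ covering a given $\ell$ up to bounded error.

If $k_\xi=m^i$ and $k'_{\xi'}=m^j$, then comparing both trees with $T_m$ gives a quasi-isometry between them that multiplies heights by $i/j$, up to bounded error. Under the stated conditions, $\ell$ and these maps together define $\psi$.

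Conversely, suppose that $\psi$ exists. Fix a large $r$. For a nonzero functional $\eta$ on $\R^d$ and $y_1,y_2\in Y$, let $\mu_\eta(y_1,y_2)$ be the infimum of $\max\eta$ over all paths in $Y$ from $y_1$ to $y_2$ with steps of length at most $r$. If $\xi$ is not a positive multiple of $\eta$, there is $a\in\Z^d$ with $\eta(a)<0<\xi(a)$. Traveling far in the direction $a$ and back lets us replace the coordinate $v_\xi$ by any vertex of the same height, while restoring the other coordinates. This has two consequences, each valid up to an error bounded in terms of $r$ and $\eta$.
\begin{itemize}
\item If $\eta$ is not a positive multiple of an element of $\Xi$, then $\mu_\eta(y_1,y_2)=\max(\eta(y_1),\eta(y_2))$.
\item If $\eta=\xi\in\Xi$, then $\mu_\eta(y_1,y_2)$ is the height at which the upward rays from the two $\xi$-coordinates merge.
\end{itemize}
The map $\psi$ carries $\mu_{\eta'\circ\ell}$ to $\mu_{\eta'}$ up to bounded error. So there is a bijection $\xi\mapsto\xi'$ with $\xi'\circ\ell=s_\xi\xi$ and $s_\xi>0$. Moreover $\psi$ induces quasi-isometries $T_{k_\xi}\to T_{k'_{\xi'}}$ that multiply heights and merging heights by $s_\xi$, up to bounded error.

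Counting the descendants of a vertex gives $\log k_\xi=s_\xi\log k'_{\xi'}$. The induced map of lower boundaries is then a bilipschitz homeomorphism $\Q_{k_\xi}\to\Q_{k'_{\xi'}}$. By Cooper's theorem \cite[Appendix]{FM1}, such a map exists only if $k_\xi$ and $k'_{\xi'}$ are powers of a common integer.
\end{proof}

\begin{lemma}\label{lem:abelian}
If $U$ is abelian, then $\Gamma$ is of tree type.
\end{lemma}

\begin{proof}
For each prime $p$, split $U\otimes\Q_p$ according to the characters $\log|\lambda_i|_p$ of $\Z^d$. Only finitely many summands, over all $p$, have nonzero character, and each such character is a positive multiple of a unique epimorphism $\xi:\Z^d\to\Z$. Let $\Xi$ be the set of these epimorphisms, and let $V_\xi$ be the sum, over all $p$, of the summands belonging to $\xi$.

The closure of the image of $U$ in $\bigoplus_\xi V_\xi$ is open and $\Z^d$-invariant. Each $V_\xi$ is expanded by some element of $\Z^d$, so this closure is everything. The image of $U\cap C$ is trivial, since $C$ acts unipotently on it. Hence $\Gamma=UC$ acts affinely on each $V_\xi$, with $U$ acting by translations and $C$ linearly.

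The group $\ker\xi$ acts on $V_\xi$ with relatively compact image, and an element $t$ with $\xi(t)=1$ expands. So there is a compact open subgroup $O_\xi$, invariant under $\ker\xi$, with $O_\xi\subset tO_\xi$. Let $k_\xi$ be the index. The cosets of the groups $t^iO_\xi$, placed at height $i$, form the tree $T_{k_\xi}$. By density, $\Gamma$ acts transitively on the space of Definition \ref{def:tree}. The stabilizer of the base point consists of the elements of $U$ that map into $\bigoplus O_\xi$.

Since $U$ is a finitely generated $\Z^d$-module, its image in each summand of character zero is bounded, and $U\subset U_0\otimes\Z_p$ for almost all $p$. So the elements of the stabilizer have bounded denominators, and the stabilizer is commensurable with $U_0$.
\end{proof}

\end{document}
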